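\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Rc{\mathrm{Rc}}
\def\Rm{\mathrm{Rm}}
\def\WW{\mathrm{W}}
\def\R{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\ep{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}

\begin{document}

\title{The Curvature Tensor of Collapsed K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper estimates the full curvature tensor of a K\"ahler manifold with bounded Ricci curvature, with no assumption on volume, energy or topology. First, we prove a collapsed form of the codimension four $\ep$-regularity theorem: if a ball of real dimension $n$ almost splits off $\R^{n-3}$, then the curvature is small outside a set of small relative volume. The same is true for holonomy $G_2$ or $\mathrm{Spin}(7)$, and for arbitrary holonomy if $\R^{n-1}$ almost splits off. In the second part, we show that on a K\"ahler surface with $|\Rc|\le 1$ and diameter at least one, the average of $|\Rm|^q$ over a unit ball is universally bounded for each $q<1/2$. The numbers $n-3$ and $1/2$ cannot be improved.
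\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

The regularity theory of Riemannian manifolds $(M^n,g)$ with bounded Ricci curvature is well developed under the noncollapsing assumption
\begin{equation}\label{noncollapse}
\Vol B_1(p)\ge v>0.
\end{equation}
Its central result is the $\ep$-regularity theorem of J. Cheeger and A. Naber \cite{CN15}: a ball which is Gromov-Hausdorff close to a ball about the vertex of a cone $\R^{n-3}\times C(Y)$ has a definite harmonic radius. For K\"ahler manifolds and other manifolds of special holonomy, codimension four regularity goes back to Cheeger, T. Colding and G. Tian \cite{CCT,CT05}. One consequence is an a priori estimate
\begin{equation}\label{apriori}
\fint_{B_1(p)}|\Rm|^q\le C(n,v,q),
\end{equation}
proved for $q<2$ in \cite{CN15} and for $q=2$ by W. Jiang and Naber \cite{JN}.

Much less is known without (\ref{noncollapse}). The Ricci-flat K\"ahler metrics of M. Gross and P. Wilson \cite{GW} contain balls which are close to a Euclidean disc and on which the curvature is arbitrarily large, so the pointwise $\ep$-regularity theorem fails. Naber and R. Zhang \cite[Section 1]{NZ} raised the problem of finding a collapsed counterpart of the theory above, that is, of the $\ep$-regularity theorem and the a priori estimates which follow from it.

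The available results replace (\ref{noncollapse}) by another hypothesis. In \cite{NZ} it is the maximality of the rank of a local fundamental group, which makes a local cover noncollapsed. For Einstein four-manifolds, Cheeger and Tian \cite{CT06} assume a bound on the energy $\int|\Rm|^2$; under such a bound, S. Sun and Zhang \cite{SZ} described the collapsed limits of hyperk\"ahler metrics. For Calabi-Yau metrics there are precise results in the presence of a holomorphic fibration or of a suitable algebraic degeneration; see, for example, \cite{GTZ,Li}. If none of this is assumed, then the curvature may blow up near every point of the limit space, even for hyperk\"ahler four-manifolds converging to flat $\R^3$ (see Section 6).

In this paper we show that no additional hypothesis is needed for K\"ahler manifolds, provided that the curvature is estimated in measure. Our argument covers the following classes. All manifolds are assumed to be complete and connected.

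\begin{definition}\label{admissible}
Let $k\ge1$ and $\kappa\ge 0$. We call $(M^n,g)$ $(k,\kappa)$-admissible if $|\Rc|\le\kappa$ and one of these conditions holds:
\begin{enumerate}
\item $k=n-3$, and $M$ is K\"ahler, or has holonomy contained in $G_2$ $(n=7)$ or in $\mathrm{Spin}(7)$ $(n=8)$;
\item $k=1$, $n=4$, $M$ is oriented, and its self-dual Weyl tensor satisfies $|\WW^+|\le\kappa$;
\item $k=n-1$.
\end{enumerate}
\end{definition}

In the first part, we prove the following $\ep$-regularity theorem.

\begin{theorem}\label{epsreg}
For each $\ep>0$ there is $\delta=\delta(n,\ep)>0$ with the following property. Let $(M^n,g)$ be $(k,\delta)$-admissible, and suppose that
\[
d_{GH}\big(B_{1/\delta}(p),B_{1/\delta}(0,z)\big)<\delta,\qquad (0,z)\in\R^k\times Z,
\]
for some length space $Z$. Then
\[
\Vol\{x\in B_1(p):|\Rm|(x)>\ep\}\le\ep\Vol B_1(p).
\]
\end{theorem}

By the work of Colding and Naber \cite{CoN}, a Ricci limit space $Y$ has a well-defined dimension: at almost every point with respect to the renormalized limit measure, the tangent cone is unique and equal to $\R^{\dim Y}$. Theorem \ref{epsreg} then has a global consequence.

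\begin{corollary}\label{limit}
Let $(M_i^n,g_i,p_i)$ be $(k,1)$-admissible manifolds which converge, in the pointed measured Gromov-Hausdorff sense, to a space $Y$ with $\dim Y\ge k$. Then, for every $R>0$,
\[
\lim_{t\to\infty}\ \limsup_{i\to\infty}\ \frac{\Vol\{x\in B_R(p_i):|\Rm|(x)>t\}}{\Vol B_R(p_i)}=0.
\]
\end{corollary}

For instance, whenever Calabi-Yau threefolds collapse to a space of real dimension at least three, their curvature stays bounded on all but an arbitrarily small fraction of the volume.

In the second part, we turn to dimension four. There only one splitting direction is required, and a distance function supplies it. This leads to an estimate of the form (\ref{apriori}) in which $v$ does not appear.

\begin{theorem}\label{main4}
There is a universal constant $C$ with the following property. Let $(M^4,g)$ be a K\"ahler surface with $|\Rc|\le1$, or an oriented four-manifold with $|\Rc|\le 1$ and $|\WW^+|\le1$. If $1\le\diam M\le\infty$, then for all $p\in M$ and $t>0$,
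\begin{equation}\label{weakhalf}
\Vol\{x\in B_1(p):|\Rm|(x)>t\}\le C\,t^{-1/2}\Vol B_1(p).
\end{equation}
In particular, for $0<q<1/2$,
\begin{equation}\label{Lq}
\fint_{B_1(p)}|\Rm|^q\le\frac{C}{1-2q}.
\end{equation}
\end{theorem}

\begin{remark}
These results are sharp in the following sense (see Section 6). The number $n-3$ cannot be replaced by $n-4$. The power $t^{-1/2}$ is optimal, and (\ref{Lq}) has no analogue for $q>1/2$. Theorem \ref{main4} is false without a lower bound on the diameter, and it is false in higher dimensions for every positive exponent.
\end{remark}

\begin{remark}
We do not settle the problem for general holonomy. It is not proved here that Theorem \ref{epsreg} holds for all Einstein manifolds with $k=n-2$ or $k=n-3$, nor that the bound on $\WW^+$ can be removed from Theorem \ref{main4}.
\end{remark}

The proofs use neither coordinates nor covering spaces. In each case of Definition \ref{admissible}, $k$ almost parallel vector fields identify the tangent bundle, on most of a ball, with a bundle $E$ whose curvature is bounded \emph{everywhere}. By a Weitzenb\"ock formula, the difference of the two connections is governed by a Dirac equation with right hand side in $L^1$. We write the solution in terms of a potential which is defined on the whole ball, including the region where the identification breaks down, and whose Laplacian is in $L^1$. The curvature is then controlled by the Hessian of this potential, for which there is a weak type estimate.

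Here is the plan of the paper. Section 2 contains the notation, two estimates for bundles of bounded curvature, and a lemma on holonomy groups. In Section 3, we prove the weak type estimate for the curvature on which everything else rests. Section 4 applies it to prove Theorem \ref{epsreg} and Corollary \ref{limit}, and Section 5 contains the proof of Theorem \ref{main4}. The examples are in Section 6.

\section{\textbf{Notation and Preliminaries}}

We write $B_r=B_r(p)$, and $\fint$ denotes the average. The letters $C$ and $c$ stand for positive constants which depend only on $n$ and may change from line to line, and $O(f)$ is a term bounded pointwise by $Cf$. All bundles carry a Euclidean metric and a metric connection $\nabla$. The curvature of a bundle $V$ is $F^V$, and $\nabla^*\nabla=-\Delta$ is its rough Laplacian. Linear maps are given the Hilbert-Schmidt norm unless stated otherwise.

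\subsection{Analysis under Ricci Curvature Bounds}

In this subsection and the next, we assume
\begin{equation}\label{standing}
|\Rc|\le1,\qquad \diam M\ge20.
\end{equation}
We recall four standard facts, none of which requires a lower volume bound. The first is the Bishop-Gromov inequality. The second is Buser's Poincar\'e inequality \cite{Bu}: if $1\le r\le10$ and $\bar h$ is the average of $h$ over $B_r$, then
\begin{equation}\label{poincare}
\fint_{B_r}|h-\bar h|^2\le C\fint_{B_r}|\nabla h|^2.
\end{equation}
The third is the Sobolev inequality \cite{SC}: there is $\gamma=\gamma(n)>1$ such that
\begin{equation}\label{sobolev}
\Big(\fint_{B_r}|h|^{2\gamma}\Big)^{1/\gamma}\le C\fint_{B_r}|\nabla h|^2,\qquad h\in H_0^1(B_r),\quad 1\le r\le4.
\end{equation}
The usual term $\fint h^2$ on the right is absorbed by (\ref{poincare}) on $B_{10}$, because $B_{10}\setminus B_4$ contains a unit ball. By Kato's inequality, (\ref{sobolev}) also holds for sections of any bundle. Finally, by \cite{CC}, there is a cutoff function
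\begin{equation}\label{cutoff}
\chi\in C_c^\infty(B_4),\qquad 0\le\chi\le1,\qquad \chi=1\text{ on }B_2,\qquad|\Delta\chi|\le C.
\end{equation}

\subsection{Bundles of Bounded Curvature}

Let $V$ be a bundle over $M$ with $|F^V|\le C$. Norms are taken over $B_2$ unless another set is indicated.

\begin{lemma}\label{L2}
If $\phi\in H_0^1(B_2;V)$ and $\nabla^*\nabla\phi=f\in L^2$, then $\phi\in H^2_{\mathrm{loc}}$ and
\[
\|\phi\|_{H^1}+\|\nabla^2\phi\|_{L^2(B_{7/4})}\le C\|f\|_2.
\]
\end{lemma}

\begin{proof}
The $H^1$ bound follows from (\ref{sobolev}), and $\phi\in H^2_{\mathrm{loc}}$ by interior regularity. For a smooth section $\phi$, put
\[
J_i=\langle\nabla_j\phi,\nabla_j\nabla_i\phi\rangle-\langle\nabla_i\phi,\Delta\phi\rangle.
\]
Then
\[
\nabla_iJ_i=\langle\nabla_i\nabla_j\phi,\nabla_j\nabla_i\phi\rangle-|\Delta\phi|^2+\langle\nabla_j\phi,[\nabla_i,\nabla_j]\nabla_i\phi\rangle.
\]
The commutator involves only $\Rc$ and $F^V$. Therefore,
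\[
|\nabla^2\phi|^2=|\Delta\phi|^2+\nabla_iJ_i+O\big(|\nabla\phi|^2+|\phi||\nabla^2\phi|\big).
\]
We integrate this against $\zeta^2$, where $\zeta$ has compact support in $B_2$, equals $1$ on $B_{7/4}$, and satisfies $|\nabla\zeta|\le C$. Since $|J|\le C|\nabla\phi||\nabla^2\phi|$, we obtain
\[
\|\zeta\nabla^2\phi\|_2\le C\big(\|\zeta\Delta\phi\|_2+\|\phi\|_{H^1(\operatorname{supp}\zeta)}\big).
\]
By approximation, this inequality holds for $\phi\in H^2_{\mathrm{loc}}$.
\end{proof}

Next we need the corresponding estimate of weak type. For functions, the Calder\'on-Zygmund theory below $L^2$ under a lower Ricci bound is due to J. Cao, L.-J. Cheng and A. Thalmaier \cite{CaChTh}. The proof below uses an obstacle decomposition, also called partial balayage. The idea of deriving weak type bounds from it is due to Y. Ouyang, D. Spector and C. Stockdale \cite{OSS}; see \cite{CJLL} for manifolds and \cite{Ou} for magnetic Laplacians.

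\begin{lemma}\label{weak}
If $\phi\in H_0^1(B_2;V)$ and $\nabla^*\nabla\phi=f_1+f_2$ with $f_1,f_2\in L^2$, then for every $t>0$,
\[
\Vol\{x\in B_{7/4}:|\nabla^2\phi|>t\}\le C\Big(\frac{\|f_1\|_1}{t}+\frac{\|f_2\|_2^2}{t^2}\Big).
\]
\end{lemma}

\begin{proof}
Let $w\in H_0^1(B_2;V)$ minimize the coercive convex functional
\[
\int_{B_2}\Big(\frac12|\nabla w|^2+t|w|-\langle f_1,w\rangle\Big),
\]
and put $\ell(\psi)=\int(\langle f_1,\psi\rangle-\langle\nabla w,\nabla\psi\rangle)$. The variations $w+s\psi$ and $(1+s)w$ give $|\ell(\psi)|\le t\|\psi\|_1$ and $\ell(w)=t\|w\|_1$. Hence $\ell$ is represented by a bounded section $\mu$, and
\[
\nabla^*\nabla w=f_1-\mu,\qquad|\mu|\le t,\qquad\langle\mu,w\rangle=t|w|\quad\text{a.e.}
\]
In particular $w\in H^2_{\mathrm{loc}}$. Let $\Sigma=\{w\ne0\}$ and $w_s=w/\sqrt{|w|^2+s^2}$. Since $\langle\nabla w,\nabla w_s\rangle\ge0$, we have $\int\langle\mu,w_s\rangle\le\int\langle f_1,w_s\rangle$. Letting $s\to0$ yields
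\begin{equation}\label{contact}
t\Vol\Sigma\le\int_\Sigma|f_1|.
\end{equation}

The derivative of a Sobolev function vanishes almost everywhere on its zero set. Thus $\nabla^2w=0$, and so $\mu=f_1$, almost everywhere outside $\Sigma$. Together with (\ref{contact}), this gives $\|\mu\|_1\le\|f_1\|_1$ and hence $\|\mu\|_2^2\le t\|f_1\|_1$. Now $\nabla^*\nabla(\phi-w)=\mu+f_2$, so Lemma \ref{L2} implies
\[
\int_{B_{7/4}\setminus\Sigma}|\nabla^2\phi|^2\le C\big(t\|f_1\|_1+\|f_2\|_2^2\big).
\]
The lemma follows from Chebyshev's inequality and (\ref{contact}).
\end{proof}

\subsection{Holonomy Groups}\label{holonomy}

An admissible manifold has a parallel reduction of its frame bundle to one of the groups $G\subset O(n)$ in the table below. For each of them we fix a second representation $\varrho:G\to O(n)$, and let $E$ be the associated bundle with its induced connection.
\[
\begin{array}{|c|c|c|c|}
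\hline
G&k&\varrho&E\\ \hline
U(m),\ n=2m&n-3&1\oplus\det_{\mathbb C}&\R^{n-2}\oplus K_M^{-1}\\ \hline
G_2,\ \mathrm{Spin}(7)&n-3&1&\R^n\\ \hline
SO(4)&1&1\oplus\Lambda^+&\R\oplus\Lambda^+\\ \hline
O(n)&n-1&1\oplus\det&\R^{n-1}\oplus\Lambda^nTM\\ \hline
\end{array}
\]
Here $1$ is a trivial representation of the appropriate dimension. The curvature of $K_M^{-1}$ is the Ricci form, that of $\Lambda^+$ is determined linearly by $\WW^+$ and $\Rc$, and the other bundles are flat. Thus, on a $(k,\kappa)$-admissible manifold,
\begin{equation}\label{FE}
|F^E|\le C\kappa.
\end{equation}

Let $V_k\subset(\R^n)^k$ be the set of orthonormal $k$-frames.

\begin{lemma}\label{stabilizer}
Let $G$, $k$, $\varrho$ be as in the table, and let $x\in V_k$. Then there is $L\in O(n)$ such that $L\varrho(h)=hL$ for every $h\in G$ which fixes $x$.
\end{lemma}

\begin{proof}
For $G=U(m)$, the complex span of $2m-3$ orthonormal vectors has complex dimension at least $m-1$. Hence the stabilizer of $x$ fixes a complex hyperplane pointwise, and acts on the orthogonal line by the complex determinant.

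In particular, the stabilizer in $SU(3)$ of three orthonormal vectors of $\R^6$ is trivial. The stabilizer of a unit vector in $\mathrm{Spin}(7)$ is $G_2$, and in $G_2$ it is $SU(3)$, in both cases with the standard action on the orthogonal complement. So for these two groups the stabilizer of $x$ is trivial.

For $G=SO(4)$, we view two-forms as skew endomorphisms and use the orthogonal decomposition $\R^4=\R x\oplus\Lambda^+(x)$; see \cite{AHS} and \cite[Section 2.2]{CaoTran}. The map $L(s,\alpha)=sx+\sqrt2\,\alpha(x)$, with $|e_1\wedge e_2|=1$, has the required property.

For $G=O(n)$, the stabilizer consists of the identity and one reflection, and the statement is clear.
\end{proof}

\section{\textbf{A Weak Type Estimate for the Curvature}}

In this section we prove the main analytic result. For a bundle $E$ of rank $n$, let $\Isom\subset\Hom(E,TM)$ be the set of linear isometries.

\begin{theorem}\label{transfer}
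Let $(M^n,g)$ have diameter at least $20$, and let $E$ be a bundle of rank $n$ over $M$. Assume that $|\Rc|\le\kappa$ and $|F^E|\le\kappa$ for some $\kappa\le1$. Given a smooth section $\Theta$ of $\Hom(E,TM)$ over $B_2$, put
\[
\cE=\kappa+\fint_{B_2}\big(|\nabla\Theta|^2+\dist^2(\Theta,\Isom)\big).
\]
Then there is an open set $\Omega\subset B_1$ with $\Vol(B_1\setminus\Omega)\le C\cE\Vol B_1$ such that, for all $t>0$,
\[
\Vol\{x\in\Omega:|\Rm|>t\}\le C\cE\,(t^{-1}+t^{-2})\Vol B_1.
\]
\end{theorem}

We may assume that $\cE<\infty$. For the rest of this section, we multiply the measure by a constant so that $\Vol B_2=1$; then $\Vol B_1\ge c$. Lemmas \ref{L2} and \ref{weak} are not affected by this normalization.

\subsection{A Harmonic Frame}

The first step is to replace $\Theta$ by a harmonic section.

\begin{lemma}\label{frame}
There are smooth functions $v\ge0$ and $T^2\ge0$ on $B_2$, and a smooth section $\Xi$ of $\Hom(E,TM)$ over $B_2$, with the following properties, where $T=\sqrt{T^2}$.

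{\bf a.} $\int_{B_2}(v^2+T^2)\le C\cE$ and $|\nabla v|\le CT$.

{\bf b.} $|\Xi|\le C$, $|\nabla\Xi|\le CT$ and $|\nabla^*\nabla\Xi|\le CT^2$. Moreover, $\Xi$ is an isometry on the open set $U=\{v<1/2\}$.

{\bf c.} For every $h\in H^1$ with compact support in $B_2$, and every $\beta>0$,
\begin{equation}\label{hardy}
\int T^2h^2\le C\int|\nabla h|^2,\qquad\int_{\{v<\beta\}}T^2h^2\le\beta\int|\nabla h|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi$ be the fibrewise nearest point projection of $\Hom(E,TM)$ onto the convex set of maps with operator norm at most one. It is $1$-Lipschitz, fixes $\Isom$, and commutes with parallel transport. Hence it increases neither the norm of the covariant derivative of a section nor its distance to $\Isom$.

Let $\Psi$ be the unique minimizer of $\int|\nabla\Psi|^2$ subject to $\Psi-\pi\Theta\in H_0^1(B_2)$. Then $\Psi$ is smooth and $\nabla^*\nabla\Psi=0$. Since $\pi\Psi$ is also a minimizer, $\Psi$ has operator norm at most one. We define
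\[
v=n-|\Psi|^2\in[0,n],\qquad T=|\nabla\Psi|.
\]
Then $\int T^2\le\cE$, and $\|\Psi-\pi\Theta\|_2^2\le C\cE$ by (\ref{sobolev}). As $v\le2\sqrt n\,\dist(\Psi,\Isom)$, part a follows.

For part b, fix a smooth function $\lambda:\R\to\R$ with $\lambda(s)=s^{-1/2}$ for $s\ge1/4$, and set $\Xi=\Psi\,\lambda(\Psi^*\Psi)$. On $U$, all eigenvalues of $\Psi^*\Psi$ lie in $[1/2,1]$, so $\Xi$ is an isometry there. Since $\Xi$ is a fixed smooth $O(n)\times O(n)$-equivariant function of the bounded harmonic section $\Psi$, the three bounds follow from the chain rule.

For part c, we have the Bochner formula $-\Delta v=2T^2$. The usual argument for positive supersolutions gives
\[
\int\frac{2T^2h^2}{v+\beta}=\int\Big(\frac{2h\langle\nabla v,\nabla h\rangle}{v+\beta}-\frac{h^2|\nabla v|^2}{(v+\beta)^2}\Big)\le\int|\nabla h|^2.
\]
This implies the second inequality in (\ref{hardy}), and also the first on taking $\beta=1$.
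\end{proof}

\subsection{A Dirac Equation for the Torsion}

Let $V=\Lambda^\bullet E\otimes E$, with the connection induced from $E$. Then $|F^V|\le C$, so Lemmas \ref{L2} and \ref{weak} apply to $V$. For $e\in E$, let $\mathbf c(e)=e\wedge\cdot-i_e$ act on the first factor. With $\{e_a\}$ an orthonormal basis of $E$, we define on all of $B_2$ the operator
\[
D\phi=\sum_a\mathbf c(e_a)\nabla_{\Xi e_a}\phi.
\]
It need not be elliptic outside $U$. Since $\mathbf c(e)$ is skew, the formal adjoint of $D$ satisfies
\begin{equation}\label{adjoint}
D^*\phi=D\phi+O(T|\phi|).
\end{equation}
On $U$, the vectors $\Xi e_a$ are orthonormal. By the Clifford relations, $D^2-\nabla^*\nabla$ and $D^*D-\nabla^*\nabla$ are therefore first order operators with smooth coefficients on $U$, and
\begin{equation}\label{square}
|D^2\phi-\nabla^*\nabla\phi|+|D^*D\phi-\nabla^*\nabla\phi|\le C\big(T|\nabla\phi|+|\phi|\big)\quad\text{on }U.
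\end{equation}
The only curvature which enters here is $F^V$.

\begin{lemma}\label{torsion}
There is a smooth section $\sigma$ of $V$ over $U$ such that
\[
|\sigma|\le CT,\qquad|D^*\sigma|\le C(T^2+\kappa),\qquad|\Rm|\le C\big(|\nabla\sigma|+T^2+\kappa\big).
\]
\end{lemma}

\begin{proof}
On $U$, we view $\theta=\Xi^{-1}=\Xi^*$ as an $E$-valued one-form. Let $\mathfrak D=d+d^*$ act on $E$-valued differential forms. We have $d^2\theta=F^E\wedge\theta$, and the Weitzenb\"ock formula for $E$-valued one-forms involves only $\Rc$ and $F^E$. Thus,
\[
\mathfrak D^2\theta=\nabla^*\nabla\theta+O(\kappa)=O(T^2+\kappa).
\]
Let $I:\Lambda^\bullet T^*M\otimes E\to V$ be the isometry induced by $\Xi$ on the first factor. It intertwines the Clifford multiplications, and $|\nabla I|\le CT$. We set $\sigma=I\mathfrak D\theta$. Then $|\sigma|\le CT$ and
\[
D\sigma=I\mathfrak D^2\theta+O(T|\sigma|).
\]
Together with (\ref{adjoint}), this proves the second inequality.

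The pullback of the Levi-Civita connection by $\Xi$ is $\nabla^E+A$, where $A=\Xi^{-1}\nabla\Xi$ takes values in the skew endomorphisms of $E$. Put $A_{abc}=\langle A(\Xi e_a)e_b,e_c\rangle$. Since $\nabla\theta=-A\theta$, the component of $\sigma$ in $\Lambda^2E\otimes E$ is
\[
\sigma_{abc}=\langle d\theta(\Xi e_a,\Xi e_b),e_c\rangle=A_{bac}-A_{abc}.
\]
As $A_{abc}=-A_{acb}$, this can be solved for $A$:
\[
2A_{abc}=-\sigma_{abc}+\sigma_{bca}-\sigma_{cab}.
\]
Hence $|\nabla A|\le C(|\nabla\sigma|+T^2)$. The last inequality now follows from the identity $\Xi^{-1}\Rm\,\Xi=F^E+dA+A\wedge A$.
\end{proof}

\subsection{Construction of a Potential}

Lemma \ref{torsion} is an elliptic equation on $U$, but we know nothing about the shape of $U$. The following lemma allows us to pass to an equation on the whole ball.

Let $\cG:H^{-1}(B_2;V)\to H_0^1(B_2;V)$ be the inverse of $\nabla^*\nabla$. Since $|\Xi|\le C$, the operators $D:H_0^1\to L^2$ and $D^*:L^2\to H^{-1}$ have norm at most $C$. Therefore
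\[
S=D\cG D^*+\cG
\]
is a bounded self-adjoint operator on $L^2(B_2;V)$. With $(\cdot,\cdot)$ the $L^2$ inner product,
\begin{equation}\label{Sform}
(a,Sa)=\|\nabla\cG D^*a\|_2^2+\|\nabla\cG a\|_2^2.
\end{equation}

\begin{lemma}\label{coercive}
There is $\beta=\beta(n)\in(0,1/2)$ such that $(a,Sa)\ge c\|a\|_2^2$ for every $a\in L^2(B_2;V)$ which vanishes outside $B_{3/2}\cap\{v<\beta\}$.
\end{lemma}

\begin{proof}
Put $\phi=\cG D^*a$ and $b=\cG a$. Let $\zeta$ be a cutoff function with compact support in $B_{7/4}$, equal to $1$ on $B_{3/2}$, with $|\nabla\zeta|\le C$. By Lemma \ref{L2}, the function $h=\zeta|\nabla b|$ satisfies $\|\nabla h\|_2\le C\|a\|_2$. So (\ref{hardy}) gives
\begin{equation}\label{Tb}
\|\zeta T\nabla b\|_2\le C\|a\|_2,\qquad\|\zeta T\nabla b\|_{L^2(\{v<\beta\})}\le C\sqrt\beta\,\|a\|_2,
\end{equation}
with $C$ independent of $\beta$. Let $\psi=\zeta Db$. Then
\[
|\nabla\psi|\le C\big(|\nabla b|+\zeta|\nabla^2b|+\zeta T|\nabla b|\big),
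\]
so $\psi\in H_0^1$ and $\|\nabla\psi\|_2\le C\|a\|_2$. It follows that
\[
(a,D\psi)=(\nabla\phi,\nabla\psi)\le C\|\nabla\phi\|_2\|a\|_2.
\]
On the other hand, on $B_{3/2}\cap\{v<\beta\}$, (\ref{square}) gives
\[
D\psi=D^2b=a+O(T|\nabla b|+|b|).
\]
We pair this with $a$, and use (\ref{sobolev}) and the second inequality in (\ref{Tb}), to arrive at
\[
\|a\|_2^2\le C\big(\|\nabla\phi\|_2+\|\nabla b\|_2\big)\|a\|_2+C\sqrt\beta\,\|a\|_2^2.
\]
For small $\beta$ the last term is absorbed, and (\ref{Sform}) finishes the proof.
\end{proof}

\begin{proof}{\bf (Theorem \ref{transfer})}
We fix $\beta$ as in Lemma \ref{coercive}, and let
\[
\Omega=B_1\cap\{v<\beta/4\}.
\]
By Lemma \ref{frame}a, $\Vol(B_1\setminus\Omega)\le C\cE$. Multiplying a function of $v$ by a cutoff function, we obtain a smooth $\eta$ with compact support in $B_{3/2}\cap\{v<\beta\}\subset U$ such that
\[
0\le\eta\le1,\qquad\eta=1\text{ on }\Omega,\qquad|\nabla\eta|\le C(1+T).
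\]
By Lemma \ref{coercive}, for every $z\in L^2(B_2;V)$,
\[
\big(z,(1-\eta^2)z+\eta S(\eta z)\big)\ge\int(1-\eta^2+c\eta^2)|z|^2\ge\min(1,c)\|z\|_2^2.
\]
Hence there is a solution $z$ of
\begin{equation}\label{penalized}
(1-\eta^2)z+\eta S(\eta z)=\eta\sigma,
\end{equation}
and $\|z\|_2^2\le C\|\eta\sigma\|_2^2\le C\cE$. We define
\[
a=\eta z,\qquad\phi=\cG D^*a,\qquad b=\cG a,
\]
so that $Sa=D\phi+b$. On $U$, we also define
\[
y=\sigma+a-D\phi-b.
\]
The function $Q=|\phi|+|\nabla\phi|+|b|+|\nabla b|+\mathbf 1_U|y|$ then satisfies
\begin{equation}\label{Q}
\|Q\|_2^2\le C\cE.
\end{equation}
Multiplying (\ref{penalized}) by $\eta$ gives $a=\eta^2y$. In particular $a=y$ on $\Omega$, that is,
\begin{equation}\label{potential}
\sigma=D\phi+b\quad\text{on }\Omega.
\end{equation}

Next we compute the Laplacian of $\phi$. Since $D^*a=\nabla^*\nabla\phi$, we have, as distributions on $U$,
\[
D^*y=D^*\sigma+(\nabla^*\nabla-D^*D)\phi-D^*b.
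\]
The second derivatives of $\phi$ cancel. By (\ref{adjoint}), (\ref{square}) and Lemma \ref{torsion}, $D^*y$ belongs to $L^2_{\mathrm{loc}}(U)$ and is bounded by $C(T^2+\kappa+TQ+Q)$. As $\eta$ has compact support in $U$, it follows that on all of $B_2$,
\[
\nabla^*\nabla\phi=D^*(\eta^2y)=\eta^2D^*y+\sum_j(\Xi e_j)(\eta^2)\,\mathbf c(e_j)y=:f,
\]
where $f\in L^2$ and
\[
|f|\le C(P+Q),\qquad P=T^2+\kappa+TQ.
\]
By Lemma \ref{frame}a and (\ref{Q}), $\|P\|_1\le C\cE$. Let $f_1=f$ on $\{P\ge Q\}$ and $f_1=0$ elsewhere, and let $f_2=f-f_1$. Then $\|f_1\|_1+\|f_2\|_2^2\le C\cE$, and Lemma \ref{weak} yields
\begin{equation}\label{hess}
\Vol\{x\in B_1:|\nabla^2\phi|>t\}\le C\cE(t^{-1}+t^{-2}).
\end{equation}

Finally, differentiating (\ref{potential}) and using Lemma \ref{torsion}, we get
\[
|\Rm|\le C\big(|\nabla^2\phi|+P+Q\big)\quad\text{a.e. on }\Omega.
\]
The theorem follows from (\ref{hess}) and Chebyshev's inequality for $P\in L^1$ and $Q\in L^2$.
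\end{proof}

\section{\textbf{Applications of the Weak Type Estimate}}

\subsection{Almost Parallel Vector Fields}

For smooth vector fields $X=(X_1,\dots,X_k)$ on $B_2$, we define
\[
\cE(X)=\fint_{B_2}\big(|\nabla X|^2+\dist^2(X,V_k)\big),
\]
where $V_k$ now denotes the orthonormal $k$-frames of each tangent space.

\begin{proposition}\label{fields}
Let $(M^n,g)$ be $(k,\kappa)$-admissible with $\diam M\ge20$. Then for all such $X$ and all $t>0$,
\[
\Vol\{x\in B_1:|\Rm|>t\}\le C\big(\kappa+\cE(X)\big)(1+t^{-2})\Vol B_1.
\]
\end{proposition}

\begin{proof}
The statement is trivial unless $\kappa+\cE(X)$ is smaller than a dimensional constant, and we assume that it is. Let $G$, $\varrho$, $E$ be as in Section \ref{holonomy}. By (\ref{FE}) and Theorem \ref{transfer}, it suffices to find a section $\Theta$ with
\begin{equation}\label{goal}
\fint_{B_2}\big(|\nabla\Theta|^2+\dist^2(\Theta,\Isom)\big)\le C\cE(X).
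\end{equation}

Given $x\in V_k\subset(\R^n)^k$, let $L$ be as in Lemma \ref{stabilizer}. Then $hx\mapsto hL\varrho(h)^{-1}$ is a well-defined smooth map from the orbit $Gx$ to $O(n)$. We compose it with the nearest point projection onto $Gx$ and multiply by a cutoff function of $d_x=\dist(\cdot,Gx)$. This gives a number $r_x>0$ and a smooth compactly supported map $\Phi_x:(\R^n)^k\to\mathrm{End}(\R^n)$ such that
\[
\Phi_x(h\xi)=h\Phi_x(\xi)\varrho(h)^{-1}\ \text{ for }h\in G,\qquad\Phi_x(\xi)\in O(n)\ \text{ if }d_x(\xi)\le3r_x.
\]
Finitely many of the sets $\{d_x<r_x\}$ cover $V_k$. We denote the corresponding data by $(\Phi_j,d_j,r_j)$, $1\le j\le N$, and put $r=\min r_j$. These choices depend only on $G$ and $k$. By equivariance, $d_j(X)$ is a function on $B_2$ and $\Phi_j(X)$ is a section of $\Hom(E,TM)$. Since the $G$-structure is parallel,
\[
|\nabla d_j(X)|\le|\nabla X|,\qquad|\nabla\Phi_j(X)|\le C|\nabla X|.
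\]

We may assume $\cE(X)\le r^2/2$, so that $\dist(X,V_k)<r$ on at least half of $B_2$. Hence, for some $j$, the function $(d_j(X)-2r_j)_+$ vanishes on a set of volume at least $\Vol B_2/(2N)$. By (\ref{poincare}), the average of its square is at most $C\cE(X)$. Consequently,
\[
\Vol\{x\in B_2:d_j(X)>3r_j\}\le C\cE(X)\Vol B_2.
\]
The section $\Theta=\Phi_j(X)$ is bounded by $C$, and is an isometry outside this set. Thus it satisfies (\ref{goal}).
\end{proof}

\subsection{Regularity in Measure}

\begin{proof}{\bf (Theorem \ref{epsreg})}
For small $\delta$, the hypothesis implies $\diam M\ge20$. We use the following theorem of Cheeger and Colding \cite{CC} (see also \cite[Section 1]{CN15}), which needs no volume assumption. Given $\ep'>0$, if $\delta=\delta(n,\ep')$ is small, then the bound $\Rc\ge-\delta$ and the Gromov-Hausdorff hypothesis imply that there are harmonic functions $u_1,\dots,u_k$ on $B_2$ with
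\[
\fint_{B_2}\Big(\sum_a|\nabla^2u_a|^2+\sum_{a,b}|\langle\nabla u_a,\nabla u_b\rangle-\delta_{ab}|\Big)\le\ep'.
\]
Let $X=(\nabla u_1,\dots,\nabla u_k)$, and let $s_1,\dots,s_k$ be its singular values. Then
\[
\dist^2(X,V_k)=\sum_a(s_a-1)^2\le\sum_a|s_a^2-1|,
\]
so $\cE(X)\le C\ep'$. It remains to apply Proposition \ref{fields} with $t=\ep$, and to choose $\ep'$ and $\delta$ so that $C(\delta+\ep')(1+\ep^{-2})\le\ep$.
\end{proof}

\begin{proof}{\bf (Corollary \ref{limit})}
Let $\nu_i=\Vol/\Vol B_1(p_i)$, and let $\nu$ and $p$ be the limit measure and base point. Fix $\ep>0$, and let $\delta\le 1$ be given by Theorem \ref{epsreg}. For $\nu$-almost every $y\in Y$ and all small $r>0$, the ball $B_{r/\delta}(y)$ is $\frac12\delta r$-close to a ball of the same radius in $\R^{\dim Y}=\R^k\times\R^{\dim Y-k}$.

The measure $\nu$ is locally doubling. By Vitali's theorem, there are finitely many disjoint balls $B_{r_j}(y_j)\subset B_{R+1}(p)$ such that each pair $(y_j,r_j)$ has the above property, $r_j^2\le\delta$, the bounding spheres are $\nu$-null, and
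\[
\nu\Big(\overline{B_R(p)}\setminus\bigcup_jB_{r_j}(y_j)\Big)\le\ep.
\]
Choose $y_{j,i}\in M_i$ converging to $y_j$. For large $i$, Theorem \ref{epsreg} applies to each $(M_i,r_j^{-2}g_i,y_{j,i})$. Hence, for $t\ge\ep\max_jr_j^{-2}$,
\[
\limsup_{i\to\infty}\nu_i\{x\in B_R(p_i):|\Rm|>t\}\le\ep+\ep\,\nu(B_{R+1}(p)).
\]
Since $\nu(B_R(p))>0$ and $\ep$ is arbitrary, the corollary follows.
\end{proof}

\section{\textbf{A Priori Estimates in Dimension Four}}

To prove Theorem \ref{main4}, we apply Proposition \ref{fields} with $k=1$ on balls of radius $t^{-1/2}$. The vector field is the gradient of a harmonic approximation to a distance function, as in \cite{CC}. For the sharp exponent, its energy must be bounded \emph{linearly} by the mass of the Laplacian of the distance function. We obtain this from the truncation argument of L. Boccardo and T. Gallou\"et \cite{BG}.

\begin{lemma}\label{linear}
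Suppose that $|\Rc|\le\kappa\le1$ and $\diam M\ge20$. Let $\rho$ be a $1$-Lipschitz function with $|\nabla\rho|=1$ almost everywhere. Assume that $\Delta\rho$ is a measure on $B_4$, with $|\Delta\rho|(B_4)\le\alpha\Vol B_4$ for some $\alpha>0$. Then there is a smooth vector field $X$ on $B_2$ with $\cE(X)\le C(\alpha+\kappa)$.
\end{lemma}

\begin{proof}
We may assume $\alpha\le1$, since otherwise $X=0$ will do. We normalize the measure so that $\Vol B_4=1$. Let $u$ be the harmonic function with $w=\rho-u\in H_0^1(B_4)$. By the maximum principle, $|w|\le8$.

For $s>0$, let $w_s=\max(-s,\min(w,s))$. It is a weak $H^1$ limit of compactly supported Lipschitz functions bounded by $s$, so it can be used as a test function in $\Delta w=\Delta\rho$. This gives
\begin{equation}\label{truncation}
\int_{\{|w|<s\}}|\nabla w|^2=\int|\nabla w_s|^2\le s\alpha.
\end{equation}
In particular $\int|\nabla w|^2\le9\alpha$. By (\ref{truncation}) and (\ref{sobolev}), $\Vol\{|w|\ge s\}\le C(\alpha/s)^\gamma$. Thus, for $\tau>0$,
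\[
\Vol\{|\nabla w|>\tau\alpha\}\le\frac{s}{\tau^2\alpha}+C\Big(\frac\alpha s\Big)^\gamma.
\]
With $s=\alpha\tau^{2/(1+\gamma)}$, the right hand side is $C\tau^{-2\gamma/(1+\gamma)}$. This is integrable at infinity because $\gamma>1$. Hence $\int|\nabla w|\le C\alpha$, and
\[
\int_{B_4}(|\nabla u|-1)^2\le\int_{B_4}\big||\nabla u|^2-1\big|\le\int_{B_4}\big(2|\nabla w|+|\nabla w|^2\big)\le C\alpha.
\]
Lastly, Bochner's formula and the cutoff function (\ref{cutoff}) yield
\[
\int_{B_2}|\nabla^2u|^2\le\frac12\int_{B_4}(|\nabla u|^2-1)\Delta\chi+\kappa\int_{B_4}|\nabla u|^2\le C(\alpha+\kappa).
\]
So we can take $X=\nabla u$.
\end{proof}

\begin{proof}{\bf (Theorem \ref{main4})}
In both cases, $M$ is $(1,1)$-admissible. Put $r=t^{-1/2}$. We may assume $r\le1/32$, since otherwise (\ref{weakhalf}) is trivial.

Fix $x\in B_1(p)$. As $\diam M\ge1$, there is a point $y$ with $d(x,y)=1/2$. Let $\rho=d(y,\cdot)$. By Laplacian comparison, $C-\Delta\rho$ is a nonnegative measure on $B_{3/8}(x)$. Testing it against a Lipschitz cutoff function equal to $1$ on $B_{1/4}(x)$, we find
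\begin{equation}\label{mass}
|\Delta\rho|(B_{1/4}(x))\le C\Vol B_1(x)\le C\Vol B_1(p).
\end{equation}

Let $\{x_i\}$ be a maximal $r$-separated subset of $B_{1/8}(x)$. The balls $B_r(x_i)$ cover $B_{1/8}(x)$. The balls $B_{4r}(x_i)$ lie in $B_{1/4}(x)$, and by the Bishop-Gromov inequality each point belongs to at most $C$ of them.

The metric $r^{-2}g$ is $(1,r^2)$-admissible and has diameter at least $32$. In this metric, the function $\rho/r$ satisfies the hypothesis of Lemma \ref{linear} at $x_i$ with
\[
\alpha_i=r^2+\frac{r\,|\Delta\rho|(B_{4r}(x_i))}{\Vol B_{4r}(x_i)},
\]
where the right hand side is computed in $g$. We apply Proposition \ref{fields} to $r^{-2}g$ at the level $1$ and scale back, obtaining
\[
\Vol\big(B_r(x_i)\cap\{|\Rm|>t\}\big)\le Cr\,|\Delta\rho|(B_{4r}(x_i))+Cr^2\Vol B_r(x_i).
\]
Summing over $i$ and using (\ref{mass}) gives
\[
\Vol\big(B_{1/8}(x)\cap\{|\Rm|>t\}\big)\le Cr\Vol B_1(p).
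\]
Since $B_1(p)$ is covered by at most $C$ balls $B_{1/8}(x)$, this proves (\ref{weakhalf}). Finally,
\[
\fint_{B_1(p)}|\Rm|^q\le1+Cq\int_1^\infty t^{q-3/2}\,dt,
\]
which gives (\ref{Lq}).
\end{proof}

Applying the theorem to $R^{-2}g$, we obtain quadratic curvature decay in the mean. It holds without assuming finite energy or finite topological type.

\begin{corollary}
Let $(M^4,g)$ be a complete noncompact Ricci-flat K\"ahler surface. Then for all $p\in M$, $R>0$ and $0<q<1/2$,
\[
\fint_{B_R(p)}|\Rm|^q\le\frac{C}{1-2q}\,R^{-2q}.
\]
\end{corollary}

\section{\textbf{Examples}}

In this section, we use some known Ricci-flat K\"ahler metrics to check that our results are sharp.

\subsection{Pointwise Estimates}
Given a finite set $P\subset\R^3$ and $s>0$, consider the Gibbons-Hawking metric \cite{GH}
\[
g=H\,dx^2+H^{-1}\vartheta^2,\qquad H=1+\frac s2\sum_{y\in P}\frac1{|x-y|},\qquad d\vartheta=*dH,
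\]
where $\vartheta$ has period $2\pi s$ on the circle fibres. It is complete and hyperk\"ahler. As $s\to0$, it converges to flat $\R^3$. Based at a point of $P$, the metric $s^{-2}g$ converges to the Taub-NUT metric, so $|\Rm|\ge cs^{-2}$ at that point. Letting $P$ become dense and taking a diagonal sequence, we get metrics which converge to $\R^3$ and whose curvature is unbounded over every open set. Thus an exceptional set is necessary in Theorem \ref{epsreg} and Corollary \ref{limit}, and it may become dense.

\subsection{The Codimension}
Let $g_0$ be a Ricci-flat K\"ahler metric on a K3 surface \cite{Yau}, and consider $(K3,s^2g_0)\times\R^{n-4}$. Its holonomy group $SU(2)$ is contained in $U(n/2)$ for even $n$, in $G_2$ for $n=7$, and in $\mathrm{Spin}(7)$ for $n=8$. As $s\to0$, these spaces converge to $\R^{n-4}$. For each fixed $t>0$, the relative volume of $\{|\Rm|>t\}$ in a unit ball tends to that of $\{\Rm_{g_0}\ne0\}$ in the K3 surface, which is positive and independent of $t$. Hence Theorem \ref{epsreg} and Corollary \ref{limit} fail with $n-4$ in place of $n-3$. The case $n=4$ shows that Theorem \ref{main4} requires the diameter bound, and the cases $n=6,8,\dots$ show that it does not extend to higher dimensions.

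\subsection{The Exponent}
Let $(M^4,g)$ be a non-flat ALH gravitational instanton \cite{BM,Hein}. It is complete and hyperk\"ahler, and $\Vol B_R(p)\le C_0R$ for $R\ge1$. Choose $p$ and $c_0\in(0,1)$ such that $|\Rm|>c_0$ on $B_{c_0}(p)$. In the unit ball about $p$ of the metric $R^{-2}g$, the set $\{|\Rm|>c_0R^2\}$ has relative volume at least $c_1/R$, with $c_1>0$ independent of $R$. Thus the power $t^{-1/2}$ in (\ref{weakhalf}) is attained. Moreover, the average of $|\Rm|^q$ over this ball is at least $c_0^qc_1R^{2q-1}$, which is unbounded if $q>1/2$.

\end{document}
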